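\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,mathrsfs}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{Def}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{art}[thm]{}

\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Gal}{{\rm Gal}}
\newcommand{\End}{{\rm End}}
\newcommand{\dist}{{\rm dist}}
\newcommand{\Acal}{{\mathscr A}}
\newcommand{\Lcal}{{\mathscr L}}
\newcommand{\Kbar}{{\overline K}}
\newcommand{\Ut}{{\widetilde U}}
\newcommand{\hh}{{\hat h}}
\newcommand{\Aan}{{A_v^{\rm an}}}
\newcommand{\dbar}{{\overline\partial}}
\newcommand{\proof}{\noindent{\bf Proof: }}
\newcommand{\qed}{\hfill $\square$}

\title{Small points and Galois groups over function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

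\begin{document}
\maketitle

\begin{abstract}
Let $A$ be an abelian variety without isotrivial part over a function field $K$ of characteristic $0$. We prove that the N\'eron--Tate height of $A$ has the Bogomolov property over every Galois extension of $K$ whose group contains no non-abelian free subgroup. This includes the maximal solvable extension of any given derived length. Nothing is assumed about the reduction of $A$, the size of its monodromy group or the ramification of the extension. Over the function field of a real curve, we obtain the same result for totally real extensions.
\end{abstract}

\section{Introduction}

Following Bombieri and Zannier \cite{BZ}, one says that a height has the Bogomolov property over an algebraic extension if its positive values there stay away from $0$. It is a basic problem to decide which Galois groups force this property. For the Weil height, the problem was formulated by Amoroso, David and Zannier \cite{ADZ}. We study it for abelian varieties over function fields of characteristic $0$, and we show that any non-trivial group law suffices.

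Let $K=k(B)$, where $k$ has characteristic $0$ and $B$ is a geometrically integral normal projective variety of positive dimension over $k$. Heights are taken with respect to a fixed ample class on $B$. Let $A$ be an abelian variety over $K$ and let $\hh$ be the N\'eron--Tate height of an even ample line bundle $L$. We say that $A$ has {\it no isotrivial part} if no non-zero abelian subvariety of $A_\Kbar$ can be defined over $\overline k$. We say that $A$ has the {\it Bogomolov property} over a subextension $F$ of $\Kbar/K$ if the set
$$\{P\in A(F)\mid \hh(P)<\varepsilon\}$$
is finite for some $\varepsilon>0$. Equivalently, $A(F)$ has finite torsion and $\hh$ has a positive lower bound on the remaining points. The main theorem reads as follows.

\begin{thm}\label{main}
Suppose that $A$ has no isotrivial part. Let $F/K$ be a Galois extension such that $\Gal(F/K)$, as an abstract group, contains no non-abelian free subgroup. Then $A$ has the Bogomolov property over $F$.
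\end{thm}

The hypothesis on $F$ holds whenever $\Gal(F/K)$ satisfies a non-trivial law. So we may take the maximal abelian extension, the maximal metabelian extension or the maximal solvable extension of any given derived length. The theorem fails for constant abelian varieties, and it fails for prosolvable groups (see Remark \ref{sharp}).

Over number fields, the Weil height has the Bogomolov property over abelian extensions by Amoroso--Dvornicich \cite{AD} and Amoroso--Zannier \cite{AZ}. This was extended in \cite{ADZ} to groups of finite exponent modulo their centre. The numbers $2^{1/n}$ show that it does not extend to metabelian groups. Abelian extensions were treated by Baker--Silverman \cite{BS} for abelian varieties and recently by Ferraguti--Pagano \cite{FP} for dynamical canonical heights. Habegger \cite{Ha} proved the property for the division field of an elliptic curve over $\Q$. Over function fields, Gubler \cite{Gu1} obtained it for extensions which are unramified at a place of totally degenerate reduction. Looper--Yap \cite{LY} proved uniform bounds for small points over a complex curve, with constants depending on the curve. We know of no earlier result which covers all metabelian extensions for an arbitrary $A$ without isotrivial part.

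\begin{cor}\label{consequences}
Under the assumptions of Theorem \ref{main}, the following holds.
\begin{itemize}
\item[(a)] For every $d\geq1$, there is $\varepsilon>0$ such that only finitely many $P\in A(\Kbar)$ satisfy $[F(P):F]\leq d$ and $\hh(P)<\varepsilon$.
\item[(b)] $A(F)$ is the direct sum of a finite group and a free abelian group.
\end{itemize}
\end{cor}

The other classical example is the field of totally real numbers, due to Schinzel \cite{Sc} for the Weil height and to Zhang \cite{Zh} for abelian varieties. It has a counterpart for the geometric height, although this height has no archimedean contribution. Let $B$ be a curve over $\R$ and let $I\subset B(\R)$ be a non-empty open arc. We call an algebraic extension of $\R(B)$ {\it totally real over $I$} if, on the curve of each finite subextension, all points above $I$ are real.

\begin{thm}\label{real}
Let $K=\R(B)$ for a curve $B$ and suppose that $A$ has no isotrivial part. Let $F_0\subset F$ be Galois extensions of $K$ such that $F_0$ is totally real over $I$ and $\Gal(F/F_0)$ contains no non-abelian free subgroup. Then $A$ has the Bogomolov property over $F$.
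\end{thm}

We work with Betti coordinates and their monodromy, as Gao--Habegger \cite{GH} and Cantat--Gao--Habegger--Xie \cite{CGHX} did for the geometric Bogomolov conjecture. The necessary facts are collected in \S2 and \S3. In \S4, we turn a relation in the Galois group into a family of loops in $B$, of positive measure, which have infinite monodromy on $A$ but lift to closed loops in $F$. Such a family forces almost all conjugates of a small point to lie close to a fixed finite subgroup. In \S5, we show that this is impossible. If $A$ degenerates at some place, we use the equidistribution theorem of \cite{Gu2}. Otherwise, a curvature computation shows that the direction from which the conjugates approach the subgroup is almost constant, and the same loops give a contradiction. The results above are deduced in \S6.

\vspace{3mm}
\centerline{\it Terminology}
\vspace{1mm}

Curves are smooth and projective. A {\it small sequence} is a sequence of pairwise distinct points $P_n\in A(\Kbar)$ with $\hh(P_n)\to0$. The Bogomolov property over $F$ means that $A(F)$ contains no small sequence. The Galois orbit of $P$ is written $O(P)$. The letter $C$ stands for positive constants which do not depend on $n$. The class of groups without non-abelian free subgroups is closed under subgroups and quotients, and we use this without further mention.

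\section{Monodromy}

Until the end of \S5, with the exception of \ref{reduction}, $B$ is a complex curve and $K=\C(B)$.

\begin{art}\rm\label{betti}
Let $U$ be a dense Zariski open subset of $B$ over which $A$ extends to an abelian scheme $\Acal$. Let $\Ut$ be the universal cover of $U$, with deck group $\Pi$. The first homology groups of the fibres over $\Ut$ are identified with one lattice $\Lambda$. We put $V:=\Lambda\otimes\R$ and $T:=V/\Lambda$. Then
$$\Acal\times_U\Ut=\Ut\times T$$
as real manifolds, and $\Pi$ acts diagonally. Its image $\Gamma\subset{\rm GL}(\Lambda)$ is the {\it monodromy group}. The projection to $T$ is the {\it Betti coordinate}.

The fibre over $t\in\Ut$ gives a complex structure $J_t$ on $V$, and $J_{\gamma t}=\gamma J_t\gamma^{-1}$. Let $H_t\subset V_\C$ be the $i$-eigenspace of $J_t$. The spaces $\overline H_t$ form a holomorphic subbundle of the trivial bundle, with quotient the Lie algebra of $\Acal$. A local section with Betti coordinate $x$ is holomorphic if and only if $dx$ is complex linear with respect to $J_t$, i.e. if and only if $\dbar x$ takes values in $\overline H_t$.

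The polarization gives a $\Gamma$-invariant hermitian form $h$ on $V_\C$. It is positive definite on $H_t$ and negative definite on $\overline H_t$, and the two spaces are orthogonal. Changing the sign on $\overline H_t$ gives the {\it Hodge norm}.
\end{art}

\begin{art}\rm\label{deligne}
Let $G$ be the identity component of the Zariski closure of $\Gamma$. We need three results from \cite{De}, 4.2.9, 4.1.2 and 4.4.3.
\begin{itemize}
\item[(a)] The group $G$ is semisimple.
\item[(b)] The $G$-invariants in $V$ and in $\End(V)$ are Hodge substructures at every $t\in\Ut$, and these Hodge structures do not depend on $t$.
\item[(c)] First homology is an equivalence between abelian schemes over $U$ and polarizable integral variations of Hodge structure of type $\{(-1,0),(0,-1)\}$.
\end{itemize}
Here (b) is the theorem of the fixed part on a finite cover of $U$. By (b) and (c), we have $V^G=0$ if $A$ has no isotrivial part.
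\end{art}

\begin{lem}\label{projector}
Let $\Delta$ be a normal subgroup of $\Gamma$ and let $N$ be the identity component of its Zariski closure. Then $N$ is semisimple. The $N$-equivariant projector $e$ from $V$ onto $V^N$ is defined over $\Q$ and commutes with $\Gamma$ and with every $J_t$.
\end{lem}

\proof The group $N$ is connected and normal in $G$, hence semisimple. It is defined over $\Q$ and normalized by $\Gamma$, so $e$ is rational and commutes with $\Gamma$. Every $N$-equivariant endomorphism commutes with $e$, so $e$ is a central idempotent of the algebra $\End_G(V)$. By \ref{deligne}(b), the circle $\{\exp(\theta J_t)\mid\theta\in\R\}$ acts on this algebra by conjugation. There are finitely many central idempotents, and hence the circle fixes each of them. \qed

\begin{cor}\label{no line}
If $A$ is simple and $\Delta$ is an infinite normal subgroup of $\Gamma$, then no line in $V_\C$ is stable under $\Delta$, and $T^\Delta$ is finite.
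\end{cor}

\proof By \ref{deligne}(c), $e$ is an idempotent of the division algebra $\End(A)\otimes\Q$. We have $e\neq1$ because $N$ is non-trivial. Hence $V^N=0$. A $\Delta$-stable line is stable under $N$, which has no non-trivial characters, so there is no such line. The compact group $T^\Delta$ has Lie algebra $V^\Delta=0$. \qed

\vspace{3mm}
The next lemma is needed only for Theorem \ref{real}.

\begin{lem}\label{real monodromy}
Suppose that $B$ and $U$ are defined over $\R$, that $A$ is defined over $\R(B)$ and that $A$ has no isotrivial part. Let $b\in U(\R)$. Let $\Delta$ be the normal subgroup of $\Gamma$ generated by the monodromies of the loops $\alpha\overline\alpha^{-1}$, where $\alpha$ runs over the loops at $b$ and $\overline\alpha$ is the complex conjugate loop. With $N$ as in Lemma \ref{projector}, we have $V^N=0$.
\end{lem}

\proof Complex conjugation lifts to an antiholomorphic involution $\iota$ of $\Ut$ which fixes a point $\tilde b$ above $b$. It induces an involution $c$ of $V$ with
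\begin{equation}\label{conjugation}
J_{\iota t}=-cJ_tc.
\end{equation}
If $\alpha$ has monodromy $g$, then $\overline\alpha$ has monodromy $cgc$. Hence $c$ normalizes $\Gamma$, $\Delta$ and $N$. In particular, $c$ commutes with $e$ and preserves $W:=V^N$.

The group $\Delta$ acts on $W$ through a finite group. So the map $g\mapsto gcg^{-1}c|_W$ takes finitely many values on $\Gamma$, and it is therefore constant on the connected group $G$. This means that $ec\in\End_G(V)$. By \eqref{conjugation}, $ec$ anticommutes with $J_{\tilde b}$. By \ref{deligne}(b), it anticommutes with every $J_t$. Using \eqref{conjugation} again, we find $J_{\iota t}=J_t$ on $W$.

Thus the holomorphic map $t\mapsto\overline H_t\cap W_\C$ is $\iota$-invariant. It is then also antiholomorphic, hence constant. Consequently $\Gamma$ preserves both a norm and a lattice on $W$, and it acts on $W$ through a finite group. We conclude that $W\subset V^G=0$. \qed

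\section{Heights}

\begin{art}\rm\label{betti form}
The bundle $L$ extends to a line bundle $\Lcal$ on $\Acal$ which is rigidified along the zero section. It carries a canonical smooth hermitian metric, for which $[2]^*\Lcal\cong\Lcal^{\otimes4}$ is an isometry. The Chern form $\omega$ of this metric is the {\it Betti form} (see \cite{YZ}, \S6.1 and \S6.2). On $\Ut\times T$, it is the pull-back of the translation invariant form on $T$ given by the polarization. So the pull-back of $\omega$ by a holomorphic section with Betti coordinate $x$ is a fixed positive multiple of $|\nabla x|^2$ times the area form. Here we use any conformal metric on the base and the Hodge norm on $V$.

Let $B'\to B$ be a cover of degree $d$ and let $P\in A(\C(B'))$. By \cite{CGHX}, Theorem B, we have
\begin{equation}\label{area}
\hh(P)=\frac1d\int_{B'\times_BU}P^*\omega.
\end{equation}
\end{art}

\begin{art}\rm\label{local functions}
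Let $v\in B$ and let $t$ be a local parameter at $v$. We embed $\Kbar$ into the completed field of Puiseux series in $t$, normalized by $\log|t|_v=-1$. Let $\Aan$ be the Berkovich space of $A$ over this field and let $\|\ \|_v$ be the canonical metric on the powers of $L$.

Consider sections $s_0,\dots,s_r\in H^0(A,L^{\otimes m})$ without a common zero. Over a small punctured disc $D^*\subset U$ around $v$, they extend to sections of $\Lcal^{\otimes m}$ without a common zero. We obtain continuous functions
$$g:=\log\max_j\|s_j\|\quad\text{on }\Acal|_{D^*},\qquad g_v:=\log\max_j\|s_j\|_v\quad\text{on }\Aan.$$
For $P\in A(\C(B'))$ and $t\in D^*$, let $g_P(t)$ be the mean of $g\circ P$ over the fibre of $B'$ above $t$, counted with multiplicities. The following comparison is a standard consequence of Tate's limit argument.
\end{art}

\begin{lem}\label{asymptotics}
For every $P\in A(\Kbar)$, we have
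$$\lim_{t\to0}\frac{g_P(t)}{\log|t|^{-1}}=\frac1{|O(P)|}\sum_{P'\in O(P)}g_v(P').$$
\end{lem}

\proof Put $f:=g\circ[2]-4g$ and $f_v:=g_v\circ[2]-4g_v$. These functions do not involve the metrics. Each is the logarithm of the ratio of the maximum norms of the two generating families $([2]^*s_j)$ and $(s_j^{\otimes4})$ of $L^{\otimes4m}$. By the Nullstellensatz over $K$, we have $|f|\leq C\log|t|^{-1}$ on all fibres with $|t|$ small. Since $g$ is bounded on each fibre and $g_v$ is bounded, we get
$$g=-\sum_{j\geq0}4^{-j-1}f\circ[2^j],\qquad g_v=-\sum_{j\geq0}4^{-j-1}f_v\circ[2^j].$$
The branches of $P$ near $v$ are given by convergent Puiseux series, and they correspond to the points $P'\in O(P)$. For fixed $j$, it follows that
$$f(2^jP'(t))=f_v(2^jP')\log|t|^{-1}+O(1).$$
We divide by $\log|t|^{-1}$ and apply dominated convergence to the series. \qed

\vspace{3mm}
We will use the geometric Bogomolov conjecture and the equidistribution theorem in the following combined form.

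\begin{thm}[\cite{CGHX}, \cite{Gu2}]\label{equidistribution}
Let $A$ be geometrically simple and not isotrivial, and let $v\in B$. There is a probability measure $\mu_v$ on $\Aan$ such that the uniform probability measures on $O(P_n)$ converge weakly to $\mu_v$ for every small sequence $(P_n)$. The support of $\mu_v$ is a single point only if $A$ has potentially good reduction at $v$.
\end{thm}

\proof By \cite{CGHX}, Theorem A, an irreducible subvariety of $A_\Kbar$ in which points of arbitrarily small height are dense is a torsion translate of an abelian subvariety. As $A_\Kbar$ is simple, every infinite subset of a small sequence is Zariski dense. For such sequences, \cite{Gu2}, Theorem 1.3, gives convergence to the Haar measure on the skeleton of $\Aan$. The skeleton is a real torus whose dimension is the toric rank of the semistable reduction at $v$. \qed

\begin{art}\rm\label{reduction}
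We explain why it is enough to prove Theorem \ref{main} for complex curves. Let $K=k(B)$ be as in the introduction and suppose that $A(F)$ contains a small sequence. Enlarging $K$ replaces $\Gal(F/K)$ by a subgroup. So we may assume that $k$ is algebraically closed. Note that $A$ has no isotrivial part if and only if the moduli point of each simple factor of $A_\Kbar$, with some polarization, has a coordinate which is transcendental over $k$.

Suppose that $\dim B\geq2$. We may take the ample class very ample. By \cite{Gu2}, 3.11 and 3.12, there is a purely transcendental extension $K'$ of $K$ which is the function field $k''(B')$ of a generic complete intersection curve $B'$ in $B$, and heights are unchanged on passing from $K/k$ to $K'/k''$. An element of $K\setminus k$ is transcendental over $k''$, because it has a zero on $B'$. The same then holds for an element of $\Kbar\setminus k$, since its minimal polynomial over $K'$ has a coefficient in $K\setminus k$. Hence $A_{K'}$ has no isotrivial part relative to $k''$.

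We may thus assume that $B$ is a curve and, again, that $k$ is algebraically closed. We replace $F$ by the field generated by the conjugates of the small sequence. All data are then defined over a countable algebraically closed subfield of $k$, which we embed into $\C$. An extension of algebraically closed constant fields changes neither the heights, nor the Galois groups, nor the condition on the moduli points.
\end{art}

\section{Split loops}

In this section, $F$ is the union of an increasing sequence of finite Galois extensions $K_n=\C(B_n)$ of $K$, of degrees $d_n$. The branch points of the covers $B_n\to B$ form a countable set, which may be dense in $B$. For this reason, we have to work with families of loops rather than with homotopy classes.

\begin{art}\rm\label{polygons}
We fix a non-constant $z\in K$ and shrink $U$ so that $z:U\to\C$ is holomorphic and unramified. Lengths, areas and gradients over $U$ refer to $|dz|$. A {\it polygon} is a loop $\alpha:[0,1]\to U$ such that $z\circ\alpha$ is piecewise affine, with non-real derivative on each piece. Every homotopy class of loops contains a polygon with the given base point.

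For real $s$ in a small compact interval around $0$, there is a unique continuous family of polygons $\alpha_s$ with $\alpha_0=\alpha$ and $z\circ\alpha_s=z\circ\alpha+s$. The interval depends only on the image of $\alpha$, and the construction commutes with products and inverses of loops. On each piece, the map $(s,\tau)\mapsto\alpha_s(\tau)$ is a local diffeomorphism. Hence it pushes Lebesgue measure forward to a measure of bounded density, and a given point lies on only finitely many $\alpha_s$.
\end{art}

\begin{Def}\rm
A loop {\it closes up} in $F$ if it avoids the branch points and all its lifts to all $B_n$ are closed. A polygon $\alpha$ is {\it split} in $F$ if $\alpha_s$ closes up in $F$ for all $s$ in a set of positive Lebesgue measure.
\end{Def}

The set of $s$ for which $\alpha_s$ closes up is a Borel set. Indeed, the condition imposed by one cover $B_n$ is locally constant outside a finite set.

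\begin{art}\rm\label{base change}
Let $K'/K$ be a finite extension. Suppose that it is unramified over $U$ and that a split polygon $\alpha$ has a closed lift $\alpha'$ to the curve of $K'$. Then $\alpha'$ is split in $FK'$, because the curve of $K_nK'$ is the normalization of a component of a fibre product.

In general, we can move $\alpha$ off the branch points of $K'/K$ by replacing it with $\alpha_s$ for a suitable density point $s$. Then we shrink $U$ and pass to a power of $\alpha$ which has a closed lift. This shows that the existence of a split polygon with monodromy of infinite order is preserved by finite extensions of $K$.
\end{art}

\begin{prop}\label{existence}
Let $F_0\subset F$ be Galois over $K$ and suppose that $\Gal(F/F_0)$ contains no non-abelian free subgroup. Let $\alpha,\beta$ be polygons with the same base point such that $\alpha_s$ and $\beta_s$ close up in $F_0$ for all but countably many small $s$. Then $w(\alpha,\beta)$ is split in $F$ for some non-trivial reduced word $w$.
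\end{prop}

\proof Discarding countably many $s$, we may assume that $\alpha_s$ and $\beta_s$ avoid the branch points of all $B_n$. Choose a compatible system of points of the curves $B_n$ above their base point. Path lifting defines a homomorphism from the free group on the two letters $\alpha_s,\beta_s$ to $\Gal(F/K)$. Its image lies in $\Gal(F/F_0)$, so its kernel contains a non-trivial word $w$. The covers are Galois, and hence all lifts of $w(\alpha,\beta)_s$ are closed. As there are only countably many words, one of them works for a set of $s$ of positive measure. \qed

\begin{art}\rm\label{almost flat}
Let $X_n:=B_n\times_B\Ut$. This Riemann surface is finite of degree $d_n$ over $\Ut$, and $\Pi$ acts on it through the second factor. Let $m_n$ be the pull-back of the area measure, divided by $d_n$. For $\Omega\subset\Ut$, we write $X_n(\Omega)$ for the preimage of $\Omega$.

Let $Y$ be a compact metric space on which $\Gamma$ acts by Lipschitz maps. A sequence of $\Pi$-equivariant locally Lipschitz maps $y_n:X_n\to Y$ is called {\it asymptotically flat} if
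$$\int_{X_n(\Omega)}|\nabla y_n|^2\,dm_n\longrightarrow0$$
for every compact $\Omega$. Here $|\nabla y_n|$ is the pointwise Lipschitz constant with respect to $|dz|$, defined away from the ramification points. We say that $(y_n)$ {\it concentrates} at a closed set $Z\subset Y$ if
$$m_n\{p\in X_n(\Omega)\mid y_n(p)\notin Z'\}\longrightarrow0$$
for every compact $\Omega$ and every open neighbourhood $Z'$ of $Z$.
\end{art}

The following proposition will be applied twice, to two different spaces $Y$.

\begin{prop}\label{concentration}
Let $\gamma$ be the class of a polygon which is split in $F$, and let $\Delta$ be the normal subgroup of $\Gamma$ generated by its monodromy. Then every asymptotically flat sequence $y_n:X_n\to Y$ concentrates at the fixed set $Y^\Delta$.
\end{prop}

\proof The function $\varphi(y):=\dist(\gamma y,y)$ is bounded and Lipschitz on $Y$. Let $\Phi_n(t)$ be the mean of $\varphi\circ y_n$ over the fibre of $X_n$ above $t\in\Ut$, and let $E_n(t)$ be the mean of $|\nabla y_n|$. By the Cauchy--Schwarz inequality, $E_n\to0$ in $L^2_{\rm loc}(\Ut)$. The function $\Phi_n$ is continuous. Outside a discrete set, it is locally Lipschitz with $|\nabla\Phi_n|\leq CE_n$. Hence it lies in $W^{1,2}_{\rm loc}(\Ut)$. The $\Phi_n$ are uniformly bounded and $\Ut$ is connected. By the Poincar\'e inequality, every subsequence therefore has a further subsequence which converges in $L^2_{\rm loc}$ to a constant $\kappa$.

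We claim that $\kappa=0$. Let $\alpha$ be the split polygon and let $S$ be the set of $s$ for which $\alpha_s$ closes up. We extend the loops periodically and lift them to a continuous family $\tilde\alpha_s:\R\to\Ut$ with $\tilde\alpha_s(\tau+1)=\gamma\tilde\alpha_s(\tau)$. For $s\in S$, each of the $d_n$ lifts $p$ of $\tilde\alpha_s$ to $X_n$ satisfies $p(\tau+1)=\gamma p(\tau)$. By equivariance, we get for $0\leq\tau\leq1$ that
$$\varphi\bigl(y_n(p(\tau))\bigr)=\dist\bigl(y_n(p(\tau+1)),y_n(p(\tau))\bigr)\leq C\int_0^2|\nabla y_n|(p(\tau'))\,d\tau'.$$
We take the mean over the lifts and integrate:
$$\int_S\int_0^1\Phi_n(\tilde\alpha_s(\tau))\,d\tau\,ds\leq C\int_S\int_0^2E_n(\tilde\alpha_s(\tau))\,d\tau\,ds.$$
By \ref{polygons}, both sides are integrals against compactly supported measures of bounded density on $\Ut$. Along our subsequence, the left side tends to $\kappa|S|$ and the right side tends to $0$. Since $|S|>0$, the claim follows. Hence $\Phi_n\to0$ in $L^2_{\rm loc}$.

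For $\beta\in\Pi$ and $p\in X_n$, we have
$$\dist\bigl(\beta\gamma\beta^{-1}y_n(p),y_n(p)\bigr)\leq C\varphi\bigl(y_n(\beta^{-1}p)\bigr).$$
It follows that $\int_{X_n(\Omega)}\dist(\gamma'y_n,y_n)\,dm_n\to0$ for every conjugate $\gamma'$ of $\gamma$ and every compact $\Omega$. Now let $Z'$ be an open neighbourhood of $Y^\Delta$. By compactness, there are finitely many conjugates $\gamma_j$ such that $\sum_j\dist(\gamma_jy,y)$ has a positive lower bound on $Y\setminus Z'$. This proves the proposition. \qed

\section{Small points near the zero section}

We keep the notation of \S4 and prove the following criterion.

\begin{thm}\label{criterion}
Let $A$ be geometrically simple and not isotrivial. Suppose that some polygon with monodromy of infinite order is split in $F$. Then $A$ has the Bogomolov property over $F$.
\end{thm}

\begin{art}\rm\label{at zero}
A point $Q_n\in A(K_n)$ has a Betti coordinate $x_n:X_n\to T$, which is smooth and equivariant. We say that $(Q_n)$ {\it concentrates at zero} if $(x_n)$ concentrates at $\{0\}$. This is a condition on means over the orbits $O(Q_n)$, so it does not depend on the choice of the fields $K_n$. It is preserved by a finite extension $K'/K$, because the orbit over $K'$ makes up a proportion at least $1/[K':K]$ of the orbit over $K$.
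\end{art}

\begin{prop}\label{good reduction}
Let $A$ be geometrically simple and not isotrivial. If a small sequence $(Q_n)$ concentrates at zero, then $A$ has potentially good reduction at every $v\in B$.
\end{prop}

\proof Suppose that this fails at $v$. By Theorem \ref{equidistribution}, the support of $\mu_v$ contains two distinct points $\xi_1,\xi_2$. We first choose a test function.

Take a section $s'$ of a power of $L$ which vanishes at neither point. The complement of its divisor is affine, and $\xi_1,\xi_2$ are distinct seminorms on the coordinate ring. So they differ on a function $s/(s')^j$, and by density we may take $s$ and $s'$ defined over $\Kbar$. One of these two sections, call it $s_0$, satisfies $\|s_0(\xi_1)\|_v\neq\|s_0(\xi_2)\|_v$. We replace $s_0$ by a power and add generating sections $s_1,\dots,s_r$ of very small norm at $v$. Then the function $g_v$ of \ref{local functions} takes different values at $\xi_1$ and $\xi_2$. Hence the open set on which $g_v$ exceeds its mean has positive measure. By Theorem \ref{equidistribution} applied to torsion points, there is a torsion point $R$ with
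\begin{equation}\label{test}
g_v(R)>\int_{\Aan}g_v\,d\mu_v.
\end{equation}
After a finite extension of $K$, the sections $s_j$ and the point $R$ are defined over $K$.

For $P\in A(\Kbar)$, let $M_P(\rho)$ be the mean of $g_P$ over the circle $|t|=\exp(-\rho)$. We have $dd^cg\geq-C\omega$. By \eqref{area}, $dd^cg_P$ is therefore bounded below on $D^*$ by a negative measure of total mass at most $C\hh(P)$, with $C$ independent of $P$. The same holds for the distribution $M_P''$. Hence, for $\rho_0<\rho_1<\rho$, we have
$$\frac{M_P(\rho)-M_P(\rho_1)}{\rho-\rho_1}\geq\frac{M_P(\rho_1)-M_P(\rho_0)}{\rho_1-\rho_0}-C\hh(P).$$
Letting $\rho\to\infty$ and using Lemma \ref{asymptotics}, we obtain
\begin{equation}\label{slope}
\frac1{|O(P)|}\sum_{P'\in O(P)}g_v(P')\geq\frac{M_P(\rho_1)-M_P(\rho_0)}{\rho_1-\rho_0}-C\hh(P).
\end{equation}

We apply this to the small sequence $P=Q_n+R$. The function $g$ is bounded and uniformly continuous over compact subsets of $D^*$. Since $(Q_n)$ concentrates at zero, we get $g_{Q_n+R}\to g_R$ in $L^1_{\rm loc}(D^*)$. Along a subsequence, $M_{Q_n+R}\to M_R$ almost everywhere. By \eqref{slope} and Theorem \ref{equidistribution}, we have
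$$\int_{\Aan}g_v\,d\mu_v\geq\frac{M_R(\rho_1)-M_R(\rho_0)}{\rho_1-\rho_0}$$
for almost all $\rho_0<\rho_1$. As $\rho_1\to\infty$, the right side tends to $g_v(R)$ by Lemma \ref{asymptotics}. This contradicts \eqref{test}. \qed

\vspace{3mm}
The case of good reduction rests on a form of Griffiths' curvature formula \cite{Gr}. The Hodge bundle may have a flat part, so its curvature alone would not suffice. We keep track of the whole derivative of the direction of a section.

\begin{lem}\label{curvature}
Let $\xi$ be a local lift to $V$ of the Betti coordinate of a holomorphic section, and write $\xi=a+\overline a$ with $a\in H_t$. Let $\partial$ and $\dbar$ be the derivatives in a local holomorphic coordinate. Where $a\neq0$, we have
$$\partial\dbar\log|a|^2=\frac{|(\partial a)^\perp|^2+|\dbar a|^2}{|a|^2}.$$
Here $|\ |$ is the Hodge norm and $\perp$ denotes the component orthogonal to $a$.
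\end{lem}

\proof The subbundle $\overline H$ is holomorphic, so $\dbar\,\overline a\in\overline H$ and $\partial a\in H$. Since $\dbar\xi\in\overline H$, we also have $\dbar a\in\overline H$. We take $h$ linear in the first variable. Then $h(\dbar a,a)=0$, and applying $\partial$ gives
$$h(\partial\dbar a,a)=-h(\dbar a,\dbar a)=|\dbar a|^2.$$
From $|a|^2=h(a,a)$, we deduce
$$\partial|a|^2=h(\partial a,a),\qquad\partial\dbar|a|^2=|\partial a|^2+|\dbar a|^2.$$
The formula follows, because $|(\partial a)^\perp|^2=|\partial a|^2-|h(\partial a,a)|^2/|a|^2$. \qed

\vspace{3mm}
\noindent{\bf Proof of Theorem \ref{criterion}: }
Suppose that $(P_n)$ is a small sequence in $A(F)$. Passing to a subsequence of the fields, we may assume that $P_n\in A(K_n)$. By \eqref{area}, the Betti coordinates of the $P_n$ are asymptotically flat. By Proposition \ref{concentration}, they concentrate at $T^\Delta$, which is finite by Corollary \ref{no line}. Let $q$ be its order and put $Q_n:=qP_n$. After passing to a subsequence, $(Q_n)$ is a small sequence of non-zero points which concentrates at zero.

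By Proposition \ref{good reduction}, $A$ has potentially good reduction everywhere. In view of \ref{base change} and \ref{at zero}, we may extend $K$ and assume that $\Acal$ is an abelian scheme over the whole of $B$. We keep the names $F,K_n,U,\Gamma,\Delta$ for the new data, and we fix a smooth conformal metric on $B$, with area form $\eta$.

For $p\in B_n$, let $\delta_n(p)$ be the distance from $Q_n(p)$ to the origin of its fibre in the Hodge metric. The complement of a suitable compact subset of $U$ has arbitrarily small area. So concentration at zero gives
\begin{equation}\label{small area}
\frac1{d_n}\int_{\{\delta_n\geq r\}}\eta\longrightarrow0\qquad\text{for every }r>0.
\end{equation}

Since $B$ is compact, we can fix $r>0$ such that the exponential map of each fibre is injective on the ball of radius $4r$. On the open set $\{\delta_n<4r\}$, we have $Q_n=\exp(\zeta_n)$ for a unique holomorphic section $\zeta_n$ of the Lie algebra with norm $\delta_n$. The zeros of $\zeta_n$ are isolated because $Q_n\neq0$. On $X_n$, let $a_n\in H_t$ be the vector corresponding to $\zeta_n$. Its norm is a fixed multiple of $\delta_n$. The line
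$$\ell_n:=\C a_n\in{\mathbb P}(V_\C)$$
extends smoothly across the zeros of $\zeta_n$. It is $\Pi$-equivariant, by the uniqueness of $\zeta_n$.

We show that $\ell_n$ is almost constant. Put $u_n:=\log\delta_n^2$. Choose a smooth function $\psi$ on $\R$ with $\psi(u)=u$ for $u\leq\log(4r^2)$ and with $\psi$ constant for $u\geq\log(9r^2)$. Then $\psi(u_n)$ is an integrable function on the compact curve $B_n$. The current $dd^c\psi(u_n)$ has total mass $0$. It is the sum of a smooth form and positive point masses at the zeros of $\zeta_n$. Therefore
$$\int_{\{0<\delta_n<2r\}}dd^cu_n\leq\int_{\{2r\leq\delta_n\leq3r\}}|dd^c\psi(u_n)|.$$
The projection $V_\C\to H_t$ depends smoothly on $t$. Hence
\begin{equation}\label{gradient}
|\nabla a_n|\leq C(|\nabla x_n|+1)
\end{equation}
on $\{\delta_n<4r\}$, where $x_n$ is the Betti coordinate of $Q_n$ and the gradients refer to the metric on $B$. By Lemma \ref{curvature} and \ref{betti form}, we get $|dd^c\psi(u_n)|\leq C(Q_n^*\omega+\eta)$ on $\{2r\leq\delta_n\leq3r\}$. Now \eqref{area} and \eqref{small area} yield
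$$\frac1{d_n}\int_{\{0<\delta_n<2r\}}dd^cu_n\leq C\Bigl(\hh(Q_n)+\frac1{d_n}\int_{\{\delta_n\geq2r\}}\eta\Bigr)\longrightarrow0.$$
Fix a hermitian norm on $V_\C$. It is comparable to the Hodge norm over each compact $\Omega\subset\Ut$. The derivative of $\ell_n$ is given by $da_n$ modulo $a_n$. So Lemma \ref{curvature} and the last estimate show that
\begin{equation}\label{direction}
\int_{X_n(\Omega)\cap\{\delta_n<2r\}}|\nabla\ell_n|^2\,dm_n\longrightarrow0.
\end{equation}

Finally, we apply Proposition \ref{concentration} to the cone over ${\mathbb P}(V_\C)$. Let $p_\ell$ be the orthogonal projector onto a line $\ell$ for our fixed norm, and put
$$Y:=\{\lambda p_\ell\mid 0\leq\lambda\leq1,\ \ell\in{\mathbb P}(V_\C)\}\subset\End(V_\C).$$
The group $\Gamma$ acts on $Y$ by $\gamma(\lambda p_\ell):=\lambda p_{\gamma\ell}$. These maps are radial extensions of smooth maps, so they are Lipschitz. By Corollary \ref{no line}, we have $Y^\Delta=\{0\}$.

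Choose a smooth function $\chi$ with values in $[0,1]$ which is $1$ on $[0,r]$ and $0$ on $[2r,\infty)$. We define $y_n:=\chi(\delta_n)p_{\ell_n}$ and extend it by $0$. This is a smooth equivariant map $X_n\to Y$. The derivative of $\chi(\delta_n)$ is supported in $\{r\leq\delta_n\leq2r\}$, where it is bounded by $C|\nabla a_n|$. By \eqref{area}, \eqref{small area}, \eqref{gradient} and \eqref{direction}, the sequence $(y_n)$ is asymptotically flat. Hence it concentrates at $\{0\}$. But $y_n$ has norm $1$ wherever $\delta_n\leq r$, and this contradicts \eqref{small area}. \qed

\section{The Bogomolov property}

It remains to produce a split polygon with infinite monodromy on the relevant simple factor of $A$. We treat the two theorems of the introduction together.

\vspace{3mm}
\noindent{\bf Proof of Theorems \ref{main} and \ref{real}: }
Suppose that $(P_n)$ is a small sequence in $A(F)$. For Theorem \ref{main}, we may assume by \ref{reduction} that $B$ is a complex curve, and we put $F_0:=K$. In both cases, we replace $F$ by the field generated by all conjugates of the $P_n$, and $F_0$ by its intersection with this field. This replaces $\Gal(F/F_0)$ by a quotient. In the real case, we then adjoin $i$ to $K$, $F_0$ and $F$. We are now in the situation of \S4, and $\Gal(F/F_0)$ still contains no non-abelian free subgroup.

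Over a finite extension $K'$ of $K$, the abelian variety $A$ is isogenous to a product of geometrically simple ones. For one of the corresponding quotients $A'$, the images of the $P_n$ form an infinite set. Their heights tend to $0$. So $A'(FK')$ contains a small sequence, and $A'$ is not isotrivial. We choose $U$ so that $K'/K$ is unramified over $U$, together with a base point $b\in U$. In the real case, we take $U$ and $z$ defined over $\R$, and $b\in I$. A point above $b$ on the curve of $K'$ determines a subgroup $\Pi'$ of finite index in $\Pi$. The real homology $V'$ of $A'$ is a $\Pi'$-equivariant quotient of $V$, hence also a $G$-equivariant one.

For Theorem \ref{main}, put $\Pi_0:=\Pi$. For Theorem \ref{real}, let $\Pi_0$ be the normal subgroup generated by the classes $\alpha\overline\alpha^{-1}$. We claim that every class in $\Pi_0$ contains a polygon whose small translates close up in $F_0$, with countably many exceptions.

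In the first case, there is nothing to prove. In the second case, let $\alpha$ be a polygon at $b$. For small real $s$, the base point of $\alpha_s$ lies in $I$, and the conjugate of $\alpha_s$ is $(\overline\alpha)_s$. Suppose that these loops avoid the branch points. On the curve of a finite subextension of the original totally real field, a lift of $\alpha_s$ joins two real points. Its conjugate is a lift of $(\overline\alpha)_s$ joining the same two points. Hence $(\alpha\overline\alpha^{-1})_s$ closes up in $F_0$. The property in the claim passes to products, inverses and conjugates, so the claim follows.

Let $N$ be the identity component of the Zariski closure of the image of $\Pi_0$ in $\Gamma$. It is semisimple, and $V^N=0$ by \ref{deligne} in the first case and by Lemma \ref{real monodromy} in the second. By complete reducibility, $N$ acts non-trivially on $V'$. The Zariski closure of the image of $\Pi_0\cap\Pi'$ in ${\rm GL}(V')$ contains the image of $N$. So the image of $\Pi_0\cap\Pi'$ is not virtually solvable. By the Tits alternative \cite{Ti}, a linear group in characteristic $0$ with this property contains a free group of rank $2$.

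We represent two free generators by polygons $\alpha,\beta$ as in the claim, with classes in $\Pi_0\cap\Pi'$. By Proposition \ref{existence}, some non-trivial word $w(\alpha,\beta)$ is split in $F$. Its monodromy on $V'$ is a non-trivial element of a free group, so it has infinite order. Its class lies in $\Pi'$. By \ref{base change}, it therefore lifts to a polygon on the curve of $K'$ which is split in $FK'$. Theorem \ref{criterion} shows that $A'(FK')$ contains no small sequence, which is a contradiction. \qed

\vspace{3mm}
\noindent{\bf Proof of Corollary \ref{consequences}: }
The compositum $F'$ of all extensions of $F$ of degree at most $d$ is Galois over $K$, and $\Gal(F'/F)$ has exponent dividing $d!$. A free subgroup of $\Gal(F'/K)$ is torsion free, so it embeds into $\Gal(F/K)$. Hence Theorem \ref{main} applies to $F'$, which proves (a).

By Theorem \ref{main}, the torsion subgroup of $A(F)$ is finite. On the quotient, $\sqrt{\hh}$ is a norm which has a positive lower bound on the non-zero elements. An abelian group with such a norm is free by a theorem of Stepr\=ans \cite{St}. This proves (b). \qed

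\begin{rem}\rm\label{sharp}
Neither hypothesis of Theorem \ref{main} can be dropped. Let $k$ be algebraically closed and let $P\in A(K)$ have positive height. The $n$-division points of $P$ have height $\hh(P)/n^2$. If $A$ is constant, then all its torsion is rational, and these points generate an abelian extension of $K$. If $A$ is arbitrary and $A[\ell]\subset A(K)$ for a prime $\ell$, then the $\ell$-power division points of $P$ generate a pro-$\ell$ extension. So the bound on the derived length is essential.
\end{rem}

\begin{rem}\rm
Theorem \ref{main} does not apply to the division field $K(A_{\rm tors})$, whose Galois group contains free subgroups. Our method also gives no information in positive characteristic or over number fields. Over a number field, division points show that the statement is false for metabelian extensions if $A$ has complex multiplication. We do not know whether it holds when $A$ has no factor with complex multiplication.
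\end{rem}

\end{document}
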